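\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{prob}[thm]{Problem}
\newtheorem{exa}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand\IN{{\mathbb N}}
\newcommand\IZ{{\mathbb Z}}
\newcommand\IQ{{\mathbb Q}}
\newcommand\IR{{\mathbb R}}
\newcommand\cL{{\mathcal L}}
\newcommand\cM{{\mathcal M}}
\newcommand\cS{{\mathcal S}}
\newcommand\cW{{\mathcal W}}
\newcommand\cst{\mathord{\circ}}
\newcommand\up{\mathord{\uparrow}}
\newcommand\down{\mathord{\downarrow}}

\title{Deciding Erd\H{o}s--Szekeres Statements in Every Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this paper, we study statements of the form ``every long sequence of points in $\IR^d$ has a long subsequence on which one of the predicates $\varphi_1,\dots,\varphi_q$ holds everywhere'', where the predicates are semialgebraic. Bukh and Matou\v{s}ek asked whether such statements are decidable, and proved that they are for $d=1$. We prove that they are decidable in every dimension, in doubly exponential time. Infinite sequences of real points do not capture the problem. We therefore encode sequences by words which record the order of their scales. We show that this encoding is a correct abstraction: a predicate holds everywhere on arbitrarily long sequences if and only if it holds on a semialgebraic image of the sequences encoded by one word. In dimension $d$, a fixed set of $2^d$ words suffices, whatever the arity and the degrees, and no smaller set does. We also obtain synthesis and quantifier elimination results.
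\end{abstract}

\section{Introduction}

\paragraph{Erd\H{o}s--Szekeres statements.}
Every long sequence of reals has a long monotone subsequence, and every large planar set in general position has a large subset in convex position~\cite{ES35}. Many results of geometric Ramsey theory have the same shape, for instance those on unavoidable Tverberg partitions~\cite{BLN17,Por18}. Bukh and Matou\v{s}ek~\cite{BM14} gave them a common form. They call a finite set $\Phi$ of predicates on tuples of points of $\IR^d$ \emph{Erd\H{o}s--Szekeres} if, for each $n$, every long enough sequence has a subsequence of length $n$ all of whose increasing tuples satisfy one and the same predicate of $\Phi$.

\paragraph{The decision problem.}
The predicates met in geometry are usually semialgebraic, so Tarski's algorithm settles any question about sequences of a fixed length. The Erd\H{o}s--Szekeres property quantifies over all lengths. Question~2 of~\cite{BM14} asks whether it is nevertheless decidable, and Question~3 asks for a description of the long sequences which are homogeneous for semialgebraic predicates. Both are answered there for $d=1$, with the help of Rosenthal's classification of indiscernible sequences of field elements~\cite{Ros81}. To our knowledge, the decision problem has remained open for every $d\ge2$.

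\paragraph{Word encoding.}
Bouyer, Brihaye and Chevalier~\cite{BBC10}, building on~\cite{BMRT04}, solve games on o-minimal hybrid systems by replacing a trajectory with the word of the pieces it visits. Durations are forgotten and only the order of events is kept. Their argument has three steps: the words determine the outcome, finitely many words occur, and the abstraction is definable, so that a decidable theory yields an algorithm. Our argument for sequences of points has a similar outline, although we use none of their theorems. Our words list the scales of a sequence from the largest to the smallest, and record whether each scale is constant, increasing or decreasing along the sequence.

\paragraph{Contributions of this paper.}
Call a predicate \emph{unbounded} if it holds everywhere on arbitrarily long sequences. We prove that a semialgebraic predicate on $\IR^d$ is unbounded if and only if it holds on a semialgebraic image of the sequences encoded by one of $2^d$ explicit words of length $2d+1$ (Theorem~\ref{thm:normal}). This describes the long homogeneous sequences in every dimension, as far as finitely many predicates can tell them apart. We then answer Question~2 of~\cite{BM14}: the Erd\H{o}s--Szekeres property is decidable in doubly exponential time, with the dimension and the arity as part of the input (Theorem~\ref{thm:dec}). Finally, if the predicates depend on real parameters, the set of parameters for which the property holds is semialgebraic and computable (Theorem~\ref{thm:param}).

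\paragraph{Related work.}
The closest work is~\cite{BM14}. Besides the case $d=1$, it treats two variants in every dimension: conjunctions of polynomial equations, and a multipartite problem. In both variants, large finite configurations exist only if infinite ones do. This fails in our setting (Example~\ref{ex:bm}). Two other lines of work address different questions.
\begin{enumerate}
\item Ramsey quantifiers assert the existence of an \emph{infinite} homogeneous set. They have been eliminated over Archimedean real closed fields~\cite{Cow79} and, efficiently, in linear arithmetics~\cite{BGLZ24}. By the same example, this is not our problem.
\item The papers~\cite{CFPSS14,EMRS14,JT23,AT26} bound the length of a sequence which forces a homogeneous subsequence. They do not determine which predicates can hold on that subsequence. We do not study such bounds here.
\end{enumerate}
Our proofs borrow three ideas. The change of coordinates in Lemma~\ref{lem:coord} is a form of P\'or's theorem on vector sequences~\cite{Por18}, of which we include a short proof. Replacing polynomials by their dominant terms is the basic device of real tropical geometry, see e.g.~\cite{Ale13}. The procedure of Subsection~\ref{sub:pure} follows the greedy scheme used to synthesize lexicographic ranking functions~\cite{ADFG10}.

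\paragraph{Plan of the paper.}
Section~\ref{sec:tools} recalls classical tools, and Section~\ref{sec:problems} states the problems. Section~\ref{sec:words} introduces the word abstraction. Section~\ref{sec:monomial} uses it to solve systems of monomial inequalities. Section~\ref{sec:main} reduces semialgebraic predicates to such systems and proves the main theorems.

\section{Classical Tools}\label{sec:tools}

In this section, we fix the notation and state the results that we use without proof, apart from Ramsey's theorem and compactness. Inequalities between vectors are read coordinatewise. We write $s^\gamma=\prod_j s_j^{\gamma_j}$ and $|\gamma|=\sum_j|\gamma_j|$.

\subsection{Definable Sets}

A \emph{formula} is a first-order formula of the ordered field $\IR$, possibly with real parameters, and \emph{definable} refers to such formulas. Formulas given to an algorithm have integer coefficients. To measure their size, we write polynomials as sums of terms, with coefficients in binary and exponents in unary. The letter $K$ always denotes an elementary extension of $\IR$.

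\begin{thm}[Quantifier elimination \cite{Tar51,BPR96}]\label{thm:qe}
Every formula is effectively equivalent, in $\IR$ and in every $K$, to a quantifier-free formula. For an existential or universal formula of size $S$ with $q$ variables in total, the latter can be computed in time $S^{O(q^2)}$.
\end{thm}

\begin{thm}[Definable choice {\cite[Ch.~6]{vdD98}}]\label{thm:choice}
For every definable $X\subseteq\IR^p\times\IR^q$, there is a map $\IR^p\to\IR^q$, definable with the same parameters, which selects a point in each nonempty fiber of $X$.
\end{thm}

\subsection{Indiscernible Sequences}

A sequence $(p_i)$ of tuples of $K$ is \emph{indiscernible over} a tuple $a$ if, for each formula $\theta$, the truth value of $\theta(a,p_{i_1},\dots,p_{i_n})$ is the same for all $i_1<\dots<i_n$. We omit $a$ when it is empty. The next result is a standard consequence of Ramsey's theorem and compactness, see~\cite[Sect.~5.1]{TZ12}.

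\begin{thm}\label{thm:ind}
Let $\theta$ be a formula. Suppose that for every $n$ there are real tuples $a,p_1,\dots,p_n$ with $\theta(a,p_{i_1},\dots,p_{i_k})$ for all $i_1<\dots<i_k$. Then, in some $K$, there are a tuple $a$ and a sequence $(p_i)_{i\in\IQ}$, indiscernible over $a$, with the same property.
\end{thm}

For $x,y\in K$, we write $x\ll y$ if $n|x|<|y|$ for all $n\in\IN$. We write $x\asymp y$ if $x,y\ne0$ and $|x|/n\le|y|\le n|x|$ for some $n\ge1$. An element $x$ is \emph{infinite} if $1\ll x$. Otherwise it is infinitely close to a unique real, its \emph{standard part}. These notions are determined by the formulas that the elements satisfy. Hence, for definable functions of an increasing tuple from an indiscernible sequence, they do not depend on the tuple.

\section{Erd\H{o}s--Szekeres Problems}\label{sec:problems}

\subsection{Predicates and Chains}

\begin{defi}
A \emph{predicate} of dimension $d$ and arity $k\ge1$ is a quantifier-free formula $\psi(x_1,\dots,x_k)$, where each $x_h$ ranges over $\IR^d$. A \emph{$\psi$-chain} is a sequence $(p_i)$ such that $\psi(p_{i_1},\dots,p_{i_k})$ holds for all $i_1<\dots<i_k$. The predicate is \emph{unbounded} if it has chains in $\IR^d$ of every finite length.
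\end{defi}

\begin{defi}[\cite{BM14}]
A finite set $\Phi$ of predicates of dimension $d$ is \emph{Erd\H{o}s--Szekeres} if, for every $n$, every long enough sequence in $\IR^d$ has a subsequence of length $n$ which is a $\varphi$-chain for some $\varphi\in\Phi$.
\end{defi}

We consider the two following problems.

\begin{prob}[Erd\H{o}s--Szekeres problem]\label{prob:es}
Given a finite set of predicates of the same dimension, decide whether it is Erd\H{o}s--Szekeres.
\end{prob}

\begin{prob}[Unboundedness problem]\label{prob:unb}
Given a predicate, decide whether it is unbounded.
\end{prob}

The first reduces to the second by a standard argument.

\begin{prop}\label{prop:es}
Let $k$ be the largest arity in $\Phi$, and let $\psi(x_1,\dots,x_k)=\bigwedge_{\varphi\in\Phi}\neg\varphi$, where a predicate of arity $k'$ is applied to $x_1,\dots,x_{k'}$. Then $\Phi$ is Erd\H{o}s--Szekeres if and only if $\psi$ is not unbounded.
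\end{prop}

\begin{proof}
Suppose that $\psi$ is unbounded. Deleting the last $k$ points of its chains gives arbitrarily long sequences in which no increasing tuple satisfies a predicate of $\Phi$. So the definition fails for $n=k$.

Suppose that $\psi$ has no chain of length $n_0$. By Ramsey's theorem, every long enough sequence has a subsequence of length $\max(n,n_0)$ on whose increasing tuples each $\varphi\in\Phi$ has a constant truth value. This subsequence is not a $\psi$-chain, so one of these values is true.
\end{proof}

\subsection{Long Chains and Infinite Chains}

One might hope to decide unboundedness by looking for an infinite chain in $\IR^d$. The next example, from~\cite{BM14}, shows that this is not correct.

\begin{exa}\label{ex:bm}
Let $d=1$ and $\psi(x_1,x_2)=(x_1>0)\wedge(x_1+1\le x_2\le2x_1)$. The sequence $n,n+1,\dots,2n$ is a chain, so $\psi$ is unbounded. However, a chain starting at $x$ has at most $x+1$ points. Long chains thus involve two scales: a large one which is constant, and a smaller one which increases.
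\end{exa}

\section{The Word Abstraction}\label{sec:words}

In this section, we encode sequences by words, and we show that the word alone determines which formulas hold.

\subsection{Encoding Scales by Words}

Let $t_1,\dots,t_n\in\IR_{>0}^\ell$, and call $(t_{1,r},\dots,t_{n,r})$ the $r$th \emph{column}. Consider the trajectory $\tau\mapsto e^\tau(t_1,\dots,t_n)$, $\tau\in\IR$, and the partition of $\IR^{n\ell}$ obtained by comparing each entry with~$1$. The word of this trajectory, in the sense of~\cite{BBC10}, records the order in which the entries reach~$1$. We need the case where the columns do so one after another, and each column does so all at once, from last to first, or from first to last. One letter per column then describes this order for every $n$.

\begin{defi}
Let $\lambda\ge2$ be an integer. A list $(s_1,\dots,s_q)$ is \emph{$\lambda$-steep} if all its entries are at least $\lambda$ and $s_j\ge s_{j+1}^\lambda$ for $j<q$. A list in $K$ is \emph{$\infty$-steep} if it is $\lambda$-steep for all $\lambda$.
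\end{defi}

\begin{defi}
Let $\omega\in\{\cst,\up,\down\}^\ell$, and let $t_1,\dots,t_n$ be $\ell$-tuples whose $r$th column is constant whenever $\omega_r=\cst$. Their \emph{list} is obtained by writing, for $r=1,\dots,\ell$ in turn,
\begin{itemize}
\item the single value $t_{1,r}$ if $\omega_r=\cst$,
\item the values $t_{n,r},\dots,t_{1,r}$ if $\omega_r=\up$,
\item the values $t_{1,r},\dots,t_{n,r}$ if $\omega_r=\down$.
\end{itemize}
For $\lambda\le\infty$, they form an \emph{$(\omega,\lambda)$-sequence} if this list is $\lambda$-steep.
\end{defi}

A subsequence of an $(\omega,\lambda)$-sequence is again one, so the notion extends to infinite index sets through their finite subsets. For finite $\lambda$, real $(\omega,\lambda)$-sequences exist in every finite length. By compactness, an $(\omega,\infty)$-sequence indexed by $\IQ$ exists in some $K$. The words $\up\cdots\up$ give a version of the stretched diagonal of~\cite{BMN11}.

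The following facts are well known. The third is essentially~\cite[Observation~2.2]{BM14}.

\begin{lem}\label{lem:steep}
Let $s\in K^q$ be $\infty$-steep.
\begin{enumerate}
\item For $\gamma\in\IQ^q\setminus\{0\}$, we have $1\ll s^\gamma$ if the first nonzero entry of $\gamma$ is positive, and $s^\gamma\ll1$ otherwise.
\item If $x\in K\setminus\{0\}$ is algebraic over $\IR(s)$, then $x\asymp s^\gamma$ for a unique $\gamma\in\IQ^q$. This applies to the nonzero values at $s$ of definable functions.
\item A formula holds at $s$ if and only if, for some $\lambda$, it holds at all real $\lambda$-steep lists of length~$q$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that the first nonzero entry $\gamma_j$ of $\gamma$ is positive, and let $\lambda\ge2|\gamma|/\gamma_j$. Every $\lambda$-steep list $u$, in $\IR$ or in $K$, satisfies $u^\gamma\ge u_j^{\gamma_j-|\gamma|/\lambda}\ge\lambda^{\gamma_j/2}$. This gives~(1). It also shows that, for large $\lambda$, a nonzero real polynomial has the sign of its lexicographically leading coefficient on all $\lambda$-steep lists. Quantifier elimination then gives~(3).

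By~(1), a nonzero polynomial in $s$ is $\asymp$ its leading monomial. In a nontrivial equation $\sum_j Q_j(s)x^j=0$, two nonzero terms must be related by $\asymp$, since otherwise one term would dominate the sum. This gives the existence in~(2), and uniqueness follows from~(1). Values of definable functions at $s$ are algebraic over $\IR(s)$ by quantifier elimination.
\end{proof}

\subsection{Witnesses}

\begin{defi}
A \emph{witness} for a predicate $\psi$ of dimension $d$ and arity $k$ is a pair $(\omega,F)$, where $\omega$ is a word of some length $\ell$ and $F:\IR^\ell\to\IR^d$ is definable, with the following property: for some $\lambda$, every real $(\omega,\lambda)$-sequence $t_1,\dots,t_k$ satisfies $\psi(F(t_1),\dots,F(t_k))$.
\end{defi}

\begin{prop}\label{prop:witness}
Every $(\omega,\infty)$-sequence is indiscernible. For any such sequence $t_1,\dots,t_k$, the pair $(\omega,F)$ is a witness for $\psi$ if and only if $\psi(F(t_1),\dots,F(t_k))$ holds. A predicate which has a witness is unbounded.
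\end{prop}

\begin{proof}
The first two claims follow from Lemma~\ref{lem:steep}(3). For the last one, $F$ maps real $(\omega,\lambda)$-sequences of any length to $\psi$-chains.
\end{proof}

\begin{exa}
The predicate of Example~\ref{ex:bm} has the witness $(\cst\up,F)$ with $F(u,v)=u+v$.
\end{exa}

\begin{exa}\label{ex:all}
Let $\varepsilon\in\{\up,\down\}^d$, and let $\psi_\varepsilon(x_1,x_2)$ state that $x_1,x_2$ is an $(\varepsilon,2)$-sequence. It has the witness $(\varepsilon,\mathrm{id})$. We claim that $\varepsilon$ is a scattered subword of $\omega$ for every witness $(\omega,F)$.

Take an $(\omega,\infty)$-sequence $t_1,t_2$. Both $F_j(t_1)$ and $F_j(t_2)$ are at least $2$, and one is at least the square of the other. They cannot have the same standard part, so they are infinite. Thus $F_j(t_i)\asymp t_i^{\gamma_j}$, where the first nonzero entry of $\gamma_j$, at some position $r(j)$, is positive. By Lemma~\ref{lem:steep}(1), the inequality between one value and the square of the other forces $\omega_{r(j)}=\varepsilon_j$. The inequalities $F_j(t_i)\ge F_{j+1}(t_{i'})$ for all $i,i'$ then force $r(j)<r(j+1)$.
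\end{exa}

\section{Solving Monomial Systems}\label{sec:monomial}

In this section, we treat constraints given by monomials. We first show that words solve them when the shared variables are unconstrained. We then reduce the general case to this one.

\begin{defi}
A \emph{monomial system} is a pair $\cS=(C,\cM)$, where $C\subseteq\IR_{>0}^\mu$ is definable and $\cM$ is a finite set of monomials, with exponents in $\IZ$, in variables $a\in\IR^\mu$ and $y_1,\dots,y_k\in\IR^m$.
\begin{itemize}
\item A \emph{solution of length $n$ and margin $B$} consists of $a\in C$ and $y_1,\dots,y_n\in\IR_{>0}^m$ such that every monomial of $\cM$ is at least $B$ at $(a,y_{i_1},\dots,y_{i_k})$, for all $i_1<\dots<i_k$.
\item $\cS$ is \emph{feasible} if it has a solution for all $n$ and $B$.
\item $\cS$ is \emph{pure} if $C=\IR_{>0}^\mu$.
\item $\cS$ is \emph{sound} for a predicate $\psi$ if there are $B$ and a definable map $X$ such that every solution of length $k$ and margin $B$ satisfies $\psi(X(a,y_1),\dots,X(a,y_k))$.
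\end{itemize}
\end{defi}

\subsection{Pure Systems and Words}\label{sub:pure}

Taking logarithms turns a pure system into a finite set $\cL$ of integer linear forms
\[
L(\alpha,\beta_1,\dots,\beta_k)=L_0(\alpha)+L_1(\beta_1)+\dots+L_k(\beta_k).
\]

\begin{defi}
A \emph{move} is a letter together with a vector $(\alpha,\beta)\in\IZ^\mu\times\IZ^m$, where $\alpha=0$ if the letter is an arrow. The \emph{value} of $L$ for this move is
\begin{itemize}
\item $L(\alpha,\beta,\dots,\beta)$ for the letter $\cst$,
\item the last nonzero number among $L_1(\beta),\dots,L_k(\beta)$ for the letter $\up$,
\item the first nonzero number among them for the letter $\down$.
\end{itemize}
In the last two cases, the value is $0$ if all these numbers vanish. The move is \emph{useful} for $\cL$ if all forms of $\cL$ have a nonnegative value and at least one has a positive value.
\end{defi}

\begin{lem}\label{lem:move}
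If $\cL$ is nonempty and feasible, it has a useful move.
\end{lem}

\begin{proof}
For a fixed letter, usefulness is a Boolean combination of homogeneous integer linear inequalities. All nontrivial ordered $\IQ$-vector spaces are elementarily equivalent. It therefore suffices to satisfy these inequalities in one such space, as we then get a solution in $\IQ$ and, by scaling, in $\IZ$. We use quotients $K/H$ by convex additive subgroups $H$.

By Theorem~\ref{thm:ind}, there are $\alpha$ and $(\beta_i)_{i\in\IQ}$ in some $K$, indiscernible over $\alpha$, such that all forms of $\cL$ are positive on all increasing tuples. Put
\[
\kappa_L=L(\alpha,\beta_0,\dots,\beta_0),\qquad
\Delta(i,j)=\sum_{L\in\cL}\sum_{h=1}^k|L_h(\beta_j-\beta_i)|\quad(i<j).
\]
If $\Delta$ vanishes, every $\kappa_L$ is positive, and $(\alpha,\beta_0)$ is useful with the letter $\cst$. So assume that $\Delta>0$.

Each map $i\mapsto L_h(\beta_i)$ is monotone by indiscernibility. Hence $\Delta(i,l)=\Delta(i,j)+\Delta(j,l)$ for $i<j<l$. Reversing both the sequence and the order of $L_1,\dots,L_k$ exchanges the two arrows, so we may assume that $\Delta(i,j)\le\Delta(j,l)$ for all $i<j<l$. Then $\delta_i=\Delta(0,i)$ satisfies $\delta_j\ge2\delta_i$ for $0<i<j$. Inserting intermediate indices, we get
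\[
\delta_i\ll\delta_j\qquad(0<i<j).
\]
For $0<i_1<\dots<i_k$ and $L\in\cL$, we have
\begin{equation}\label{eq:sum}
\kappa_L+\sum_{h=1}^kL_h(\beta_{i_h}-\beta_0)>0,\qquad |L_h(\beta_{i_h}-\beta_0)|\le\delta_{i_h}.
\end{equation}

\emph{Case 1: $|\kappa_{L}|\ge\delta_i$ for some $L$ and some $i>0$.} By indiscernibility, this holds for $i=2$. Let $H=\{x\mid |x|\le n\delta_1\text{ for some }n\in\IN\}$. Then this $\kappa_L$ is not in $H$. By~\eqref{eq:sum} with $i_k\le1$, every $\kappa_{L'}$ is nonnegative in $K/H$. So the image of $(\alpha,\beta_0)$ is useful with the letter $\cst$.

\emph{Case 2: $|\kappa_L|<\delta_i$ for all $L$ and all $i>0$.} Let $H=\{x\mid |x|<\delta_i\text{ for all }i>0\}$. It contains every $\kappa_L$, and it is a convex subgroup because $\delta_{i/2}\ll\delta_i$. Call $(L,h)$ \emph{active} if $L_h(\beta_j-\beta_0)\notin H$ for some $j>0$. In that case $|L_h(\beta_j-\beta_0)|\ge\delta_i$ for some $i>0$, which we may take smaller than $j$. By indiscernibility this holds whenever $0<i<j$, and by inserting an intermediate index we get
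\[
\delta_i\ll L_h(\beta_j-\beta_0)\qquad(0<i<j).
\]
Let $h$ be the last active index of a form $L$, if there is one. In~\eqref{eq:sum}, the $h$th summand dominates the earlier ones, by the bound on them. It also dominates $\kappa_L$ and the later ones, which lie in $H$. It is thus positive, and so $L_h(\beta_1-\beta_0)$ is positive in $K/H$. Finally, some pair is active because $\delta_1\notin H$. So the image of $(0,\beta_1-\beta_0)$ is useful with the letter $\up$.
\end{proof}

We now describe the \emph{word procedure}. Start with $\cL_1=\cL$. While $\cL_r$ is nonempty, choose a useful move $(\omega_r,\alpha^r,\beta^r)$ for $\cL_r$, and let $\cL_{r+1}$ consist of the forms of $\cL_r$ with value $0$. The procedure \emph{fails} if at some step there is no useful move. It stops after at most $|\cL|$ steps.

\begin{prop}\label{prop:pure}
Whatever moves are chosen, the word procedure succeeds if and only if the pure system is feasible. In that case, let $\omega$ be the word produced, and let $a(t)$ and $y(t)$ be the monomial maps given by
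\[
(\log a(t),\log y(t))=\sum_r(\log t_r)\,(\alpha^r,\beta^r).
\]
For every $B$ there is $\lambda$ such that these maps send every real $(\omega,\lambda)$-sequence to a solution of margin $B$.
\end{prop}

\begin{proof}
If $\cL$ is feasible, so is each $\cL_r$, and the procedure succeeds by Lemma~\ref{lem:move}.

Suppose that it succeeds. The map $a$ involves only the positions of the letter $\cst$, so it is constant along an $(\omega,\lambda)$-sequence $t_1,\dots,t_k$. Let $L\in\cL_r\setminus\cL_{r+1}$. After substitution, the corresponding monomial becomes a monomial in the list of $t_1,\dots,t_k$. Its exponents in the columns before $r$ vanish, and its first nonzero exponent is the value of $L$ for the $r$th move. This value is positive. By Lemma~\ref{lem:steep}, the monomial is at least $B$ once $\lambda$ is large. This proves the last claim, which implies feasibility.
\end{proof}

\begin{exa}
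Take the monomials $y_1$, $y_2/y_1$ and $a/y_2$. The move $(\cst,1,0)$ gives them the values $0,0,1$. The move $(\up,0,1)$ then gives the value $1$ to the first two. We recover the word $\cst\up$ of Example~\ref{ex:bm}. If $a/y_2$ is replaced by $1/y_2$, no move is useful.
\end{exa}

\subsection{Dominance Patterns}

Let $\chi(c,y)$ be a quantifier-free formula. We expand its polynomials in $y$, with coefficients which are polynomials in $c$. Let $T\ge2$ bound the total number of terms.

\begin{defi}
A \emph{pattern} of $\chi$ assigns a sign in $\{-,0,+\}$ to each coefficient. In each polynomial having a term of nonzero sign, it also marks one such term. The pattern is \emph{accepting} if $\chi$ evaluates to true when each polynomial receives the sign of its marked term, or $0$ if there is none.

A point $(c,y)$ with $y>0$ \emph{follows} the pattern \emph{with margin $B$} if the coefficients have the assigned signs at $c$, and each marked term is, in absolute value, at least $B$ times every other term of its polynomial.
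\end{defi}

\begin{lem}\label{lem:pattern}\leavevmode
\begin{enumerate}
\item If $(c,y)$ follows a pattern with margin $T$, then $\chi(c,y)$ holds if and only if the pattern is accepting.
\item Consider at most $\Theta$ pairs of terms $(ey^\nu,e'y^{\nu'})$, with $e,e'$ nonzero reals and $\nu\ne\nu'$ integer vectors. Let $B>1$ and $N>B^{2\Theta}$. Then every box $\prod_j[b_j,Nb_j]$ with $b>0$ contains a point at which the absolute values of the two terms of each pair differ by a factor of at least $B$.
\end{enumerate}
\end{lem}

\begin{proof}
In~(1), each marked term exceeds the sum of the other terms in absolute value.

For~(2), take logarithms. The box becomes a cube of side $\log N$, and each pair excludes a slab $|\langle\nu-\nu',\log y\rangle+\log|e/e'||<\log B$. Choose a coordinate in which $\nu$ and $\nu'$ differ. A line in that direction meets the slab in length at most $2\log B$. So the slabs together cover at most a fraction $2\Theta\log B/\log N<1$ of the cube.
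\end{proof}

\subsection{Reduction to Pure Systems}

The set $C$ of a system $\cS=(C,\cM)$ may be too thin to contain a box, so we thicken it. Let $\widehat C(b,N)$ be a quantifier-free formula equivalent to
\[
N\ge1\ \wedge\ \exists a\in C\ (b\le a\le Nb).
\]
We expand its polynomials in $(b,N)$, so that their coefficients are real numbers. Consider the accepting patterns $\pi$ of $\widehat C$ which give these coefficients their actual signs. For each of them, let $\cS_\pi$ be the pure system with shared variables $(b,N)$ and the following monomials:
\begin{itemize}
\item the quotient of each marked monomial by each other monomial of nonzero sign in the same polynomial;
\item the monomial $N^{-|\kappa|}b^\kappa y^\nu$ for each $a^\kappa y^\nu\in\cM$, where $y=(y_1,\dots,y_k)$.
\end{itemize}

\begin{prop}\label{prop:purify}
If $\cS$ is sound for $\psi$, so is every $\cS_\pi$. If $\cS$ is feasible, so is some $\cS_\pi$.
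\end{prop}

\begin{proof}
Let $Z\ge1$ bound the ratios between absolute values of nonzero coefficients of $\widehat C$, and let $T\ge2$ bound the number of terms.

Let $\cS$ be sound with margin $B$. Take a solution $(b,N,y)$ of $\cS_\pi$ of length $k$ and margin $\max(B,TZ)$. Then $(b,N)$ follows $\pi$ with margin $T$, so $\widehat C(b,N)$ holds. Definable choice gives $a=a(b,N)\in C$ with $b\le a\le Nb$. We have $a^\kappa y^\nu\ge N^{-|\kappa|}b^\kappa y^\nu\ge B$, so $(a,y)$ is a solution of $\cS$ of margin $B$. Composing the two definable maps shows that $\cS_\pi$ is sound.

Let $\cS$ be feasible, let $n\ge T$, and fix $N_0>(nZ)^{2T^2}$. Take a solution $(a,y_1,\dots,y_n)$ whose margin is at least $nN_0^{3|\kappa|}$ for every $\kappa$ occurring in $\cM$. The formula $\widehat C$ holds on the whole box
\[
a/N_0\le b\le a,\qquad N_0\le N\le N_0^2.
\]
By Lemma~\ref{lem:pattern}, some point $(b,N)$ of this box follows an accepting pattern $\pi$ with margin $nZ$. Moreover $N^{-|\kappa|}b^\kappa\ge N_0^{-3|\kappa|}a^\kappa$. Hence $(b,N,y_1,\dots,y_n)$ is a solution of $\cS_\pi$ of length $n$ and margin $n$. One pattern occurs for infinitely many $n$, and its system is feasible.
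\end{proof}

\section{Semialgebraic Predicates}\label{sec:main}

We now fix a predicate $\psi$ of dimension $d$ and arity $k$. We first find coordinates in which long chains resist large multiplicative errors. This lets us replace $\psi$ by monomial systems. We then bound the length of the words, and conclude with decidability.

Each term of a polynomial of $\psi$ is a multiple of a product of $k$ monomials, one in each $x_h$. Let $f:\IR^d\to\IR^M$ list all these monomials, together with $1$. Then
\[
\psi(x_1,\dots,x_k)=\widetilde\psi(f(x_1),\dots,f(x_k)),
\]
where $\widetilde\psi$ is a Boolean combination of sign conditions on $k$-linear forms $P$ on $\IR^M$. For an $M\times m$ matrix $U$ with columns $U_1,\dots,U_m$, we have
\begin{equation}\label{eq:expand}
P(Ug_1,\dots,Ug_k)=\sum_{J\in\{1,\dots,m\}^k}P_J(U)\,g_{1,J_1}\cdots g_{k,J_k},
\end{equation}
where $P_J(U)=P(U_{J_1},\dots,U_{J_k})$.

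\subsection{Robust Coordinates}

\begin{lem}\label{lem:coord}
Let $(p_i)_{i\in\IQ}$ be an indiscernible sequence in $K^d$. There are $m\in\{1,\dots,M\}$, a finite set $E\subseteq\IQ\setminus(0,1)$, a matrix $U\in K^{M\times m}$ of rank $m$, and vectors $g_i\in K_{>0}^m$ for $0<i<1$, such that:
\begin{enumerate}
\item $f(p_i)=Ug_i$;
\item $U$ is a definable function of $(p_e)_{e\in E}$, and $g_i$ is a definable function of $(p_e)_{e\in E}$ and $p_i$, the same function for all $i$;
\item for each form $P$, either all $P_J(U)$ vanish, or there is $J$ such that, for all $0<i_1<\dots<i_k<1$, every other term in the expansion~\eqref{eq:expand} of $P(Ug_{i_1},\dots,Ug_{i_k})$ is $\ll$ the term of index $J$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $W$ be the $K$-span of the vectors $v_i=f(p_i)$, and let $m\ge1$ be its dimension. Choose $m$ coordinates onto which $W$ projects bijectively. Let $[i_1,\dots,i_m]$ be the determinant of $v_{i_1},\dots,v_{i_m}$ in these coordinates. It is nonzero for some increasing tuple, so it has the same nonzero sign for all of them. Changing the sign of the bracket if necessary, we assume that it is positive.

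Fix indices $l_1<\dots<l_m\le0$ and $1\le r_2<\dots<r_m$, and let $E$ be the set of these indices. For $i\in\IQ$, put
\[
g_{i,j}=[l_1,\dots,l_{j-1},i,r_{j+1},\dots,r_m].
\]
This is a linear function of $v_i$. It is positive for $0<i<1$ and for $i=l_j$, and it vanishes for $i=l_1,\dots,l_{j-1}$. So the matrix $(g_{l_1}\cdots g_{l_m})$ is triangular and invertible. The matrix $U=(v_{l_1}\cdots v_{l_m})(g_{l_1}\cdots g_{l_m})^{-1}$ has rank $m$ and satisfies~(1) and~(2).

We next show that
\begin{equation}\label{eq:growth}
g_{i,j'}/g_{i,j}\ \ll\ g_{i',j'}/g_{i',j}\qquad(0<i<i'<1,\ j<j').
\end{equation}
It suffices to treat $j'=j+1$. For indices $i_1<i_2<\cdots$ in $[l_j,r_{j+1}]$, and for $u<v<w<x$, write
\[
D_{uv}=[l_1,\dots,l_{j-1},i_u,i_v,r_{j+2},\dots,r_m]>0,\qquad
\rho_{uvwx}=\frac{D_{uw}D_{vx}}{D_{uv}D_{wx}}.
\]
The Pl\"ucker relation $D_{uw}D_{vx}=D_{uv}D_{wx}+D_{ux}D_{vw}$ gives $\rho_{uvwx}>1$ and
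\[
\frac1{\rho_{2345}}+\frac{\rho_{1235}}{\rho_{1234}}
=\frac{D_{23}D_{45}+D_{25}D_{34}}{D_{24}D_{35}}=1.
\]
By indiscernibility, either all these cross-ratios are infinite, or they all have the same standard part $\sigma\ge1$. The second case gives $1/\sigma+1=1$, which is impossible. For $(i_1,i_2,i_3,i_4)=(l_j,i,i',r_{j+1})$, the number $\rho_{1234}$ is the quotient of the right side of~\eqref{eq:growth} by its left side. This proves~\eqref{eq:growth}.

Finally, take $J\ne J'$ with $P_J(U)$ and $P_{J'}(U)$ nonzero. By~(2) and indiscernibility, the relation ($\ll$, $\asymp$ or $\gg$) between the two terms is the same for all increasing tuples in $(0,1)$. Choose $h$ with $J_h\ne J'_h$ and move the index $i_h$ alone. By~\eqref{eq:growth}, the quotient of the two terms is multiplied or divided by an infinite factor. So the relation is not $\asymp$. The nonzero terms are therefore totally ordered by $\ll$, which gives~(3).
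\end{proof}

\begin{cor}\label{cor:robust}
If $\psi$ is unbounded, there is $m\le M$ with the following property. For all integers $n,N\ge1$, there are $U\in\IR^{M\times m}$, points $p_1,\dots,p_n\in\IR^d$ and vectors $g_1,\dots,g_n\in\IR^m_{>0}$ with $f(p_i)=Ug_i$, such that $\widetilde\psi(Ug'_1,\dots,Ug'_k)$ holds whenever $i_1<\dots<i_k$ and $g_{i_h}/N\le g'_h\le Ng_{i_h}$ for all $h$.
\end{cor}

\begin{proof}
Apply Lemma~\ref{lem:coord} to an indiscernible $\psi$-chain given by Theorem~\ref{thm:ind}, and take $n$ indices in $(0,1)$. The allowed errors multiply each term of~\eqref{eq:expand} by a factor in $[N^{-k},N^k]$. By item~(3) of the lemma, they do not change the sign of any form $P$. So the statement holds in $K$. For fixed $n$ and $N$ it is first-order, hence it holds in $\IR$.
\end{proof}

\subsection{From Predicates to Monomial Systems}

Let $1\le m\le M$, and let $c=(U,N)$ consist of an $M\times m$ matrix and a number. Let $\chi_m(c,y_1,\dots,y_k)$ be a quantifier-free formula equivalent to the conjunction of
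\begin{align}
&\bigwedge_{h=1}^k\exists x\,\exists g\ \bigl(f(x)=Ug\ \wedge\ y_h\le g\le Ny_h\bigr),\label{eq:exists}\\
&\forall g_1\cdots\forall g_k\ \Bigl(\bigwedge_{h=1}^k y_h\le g_h\le Ny_h\ \Rightarrow\ \widetilde\psi(Ug_1,\dots,Ug_k)\Bigr).\label{eq:forall}
\end{align}
Thus each $y_h$ describes a box which contains the coordinates of an actual point, and any choice within the boxes satisfies the predicate. The $k$ points can therefore be chosen independently of each other.

We expand the polynomials of $\chi_m$ in $y=(y_1,\dots,y_k)$. An accepting pattern $\sigma$ defines a monomial system $\cS^{m,\sigma}=(C,\cM)$ as follows. Let $R_1(c),\dots,R_\mu(c)$ be the coefficients to which $\sigma$ assigns a nonzero sign.
\begin{itemize}
\item $C$ is the set of vectors $(|R_1(c)|,\dots,|R_\mu(c)|)$, where $c$ ranges over the points at which all coefficients have the signs assigned by $\sigma$.
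\item $\cM$ contains $a_ey^\nu/(a_{e'}y^{\nu'})$ whenever $R_ey^\nu$ is marked and $R_{e'}y^{\nu'}$ is another term of the same polynomial.
\end{itemize}

\begin{prop}\label{prop:reduce}
Every $\cS^{m,\sigma}$ is sound for $\psi$. If $\psi$ is unbounded, one of these systems is feasible.
\end{prop}

\begin{proof}
Let $T\ge2$ bound the number of terms of every $\chi_m$.

By definable choice, each $a\in C$ comes from a point $c(a)$ depending definably on $a$. Likewise, let $x(c,y_h)$ be a definable choice of the point $x$ in~\eqref{eq:exists}, the same map for all $h$. Take a solution $(a,y)$ of length $k$ and margin $T$. Then $(c(a),y)$ follows $\sigma$ with margin $T$, so it satisfies $\chi_m$. By~\eqref{eq:exists} and~\eqref{eq:forall}, the points $x(c(a),y_h)$ satisfy $\psi$. This proves soundness.

Let $\psi$ be unbounded, and take $m$ from Corollary~\ref{cor:robust}. Let $n\ge T$, put $\Theta=n^kT^2$, and apply the corollary with an integer $N>n^{2\Theta}$. Put $c=(U,N)$. On the whole box
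\[
g_i/N\le y_i\le g_i\qquad(i=1,\dots,n),
\]
the formula $\chi_m(c,y_{i_1},\dots,y_{i_k})$ holds for all $i_1<\dots<i_k$. Apply Lemma~\ref{lem:pattern}(2) to the pairs of nonzero terms of a same polynomial, for all these tuples at once. We get a point of the box at which every increasing tuple follows some pattern with margin $n$. These patterns are accepting by Lemma~\ref{lem:pattern}(1).

By Ramsey's theorem, there is a subsequence, whose length tends to infinity with $n$, on which the pattern is constant. One pattern $\sigma$ arises in this way for infinitely many $n$, and $\cS^{m,\sigma}$ is feasible.
\end{proof}

\begin{cor}\label{cor:equiv}
The following are equivalent:
\begin{enumerate}
\item $\psi$ is unbounded;
\item the word procedure succeeds on one of the finitely many pure systems $(\cS^{m,\sigma})_\pi$;
\item $\psi$ has a witness $(\omega,F)$.
\end{enumerate}
If $\psi$ has integer coefficients, $F$ can be taken definable without parameters.
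\end{cor}

\begin{proof}
Propositions~\ref{prop:reduce}, \ref{prop:purify} and~\ref{prop:pure} show that (1) implies (2). Assume~(2). The pure system is sound for $\psi$, with some map $X$. By Proposition~\ref{prop:pure}, the map $F(t)=X(a(t),y(t))$, extended by $0$ outside the positive orthant, gives a witness. It is built from monomial maps and definable choices, so it needs no new parameters. Finally, (3) implies (1) by Proposition~\ref{prop:witness}.
\end{proof}

\subsection{Finiteness of the Set of Words}

So far, the length of the word depends on the predicate. We now bound it in terms of the dimension alone. Let
\[
\cW_d=\bigl\{\cst\,\varepsilon_1\,\cst\,\varepsilon_2\cdots\cst\,\varepsilon_d\,\cst\ \bigm|\ \varepsilon\in\{\up,\down\}^d\bigr\}.
\]

\begin{prop}\label{prop:short}
If $\psi$ has a witness $(\omega,F)$, it has one whose word is in $\cW_d$ and whose map is $F$ composed with a monomial map.
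\end{prop}

\begin{proof}
Take an $(\omega,\infty)$-sequence $(t_i)_{i\in\IQ}$. The points $p_i=F(t_i)$ form an indiscernible $\psi$-chain, to which we apply Lemma~\ref{lem:coord}. For $0<i<1$, let $u_i$ be the list of the finite sequence $(t_e)_{e\in E\cup\{i\}}$. Then $(u_i)_{0<i<1}$ is an $(\omega^+,\infty)$-sequence, where $\omega^+$ is $\omega$ with letters $\cst$ inserted around each arrow.

We have $p_i=F^+(u_i)$, where $F^+$ is $F$ composed with a projection. We also have $g_i=G(u_i)$ and $U=V(u_i)$ for definable maps $G$ and $V$, where $V$ involves only the positions of $\cst$ in $\omega^+$. By items~(2) and~(3) of Lemma~\ref{lem:steep}, there are rational vectors $\gamma_j$ and $\eta_{P,J}$ such that \emph{every} $\infty$-steep list $u$ of length $|\omega^+|$ satisfies:
\begin{itemize}
\item $f(F^+(u))=V(u)G(u)$, and $0<G_j(u)\asymp u^{\gamma_j}$ for $j=1,\dots,m$;
\item $P_J(V(u))$ has the sign of $P_J(U)$, and $P_J(V(u))\asymp u^{\eta_{P,J}}$ if this sign is nonzero.
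\end{itemize}
The vectors $\eta_{P,J}$ vanish at the positions of arrows.

We claim that the matrix $(\gamma_{j,r})$, with $r$ ranging over the positions of arrows, has rank at most $d$. Let $K_0\subseteq K$ consist of the elements which are algebraic over the field generated by $\IR$ and the constant entries of $u_i$. Each nonzero element of $K_0$ is $\asymp$ a monomial in these entries. Suppose that $d+1$ rows of the matrix are independent. In a nonzero polynomial over $K_0$ in the corresponding $g_{i,j}$, no two terms are then related by $\asymp$, so the polynomial does not vanish. These $d+1$ elements are thus algebraically independent over $K_0$. But $U$ has rank $m$ and entries in $K_0$, so all $g_{i,j}$ lie in the field $K_0(p_i)$. Its transcendence degree over $K_0$ is at most $d$, a contradiction.

Call an arrow position $r$ \emph{redundant} if the vector $(\gamma_{j,r})_j$ is a linear combination of the vectors at earlier arrow positions. Let $\omega'$ be $\omega^+$ with every redundant arrow replaced by $\cst$. By the claim, $\omega'$ has at most $d$ arrows. We show that $(\omega',F^+)$ is a witness.

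Let $J$ be the index of the dominant term of a form $P$, and let $J'$ be the index of another nonzero term. On a sequence $w_1,\dots,w_k$ which is either an $(\omega^+,\infty)$-sequence or an $(\omega',\infty)$-sequence, the matrix $V(w_h)$ does not depend on $h$, and the quotient of these two terms is
\[
\asymp\ w_1^{\,\eta_{P,J}-\eta_{P,J'}}\prod_{h=1}^k w_h^{\,\gamma_{J_h}-\gamma_{J'_h}}.
\]
For $\omega^+$ this quotient is infinite. So, as a monomial in the list of the sequence, it has a positive first nonzero exponent. This exponent is not in a redundant column $r$. Indeed, the exponent of $w_{h,r}$ is $\gamma_{J_h,r}-\gamma_{J'_h,r}$, which is a linear combination of the exponents of the $w_{h,r'}$ at earlier arrow positions $r'$. Passing to $\omega'$ only merges the entries within each redundant column, so the first nonzero exponent is unchanged. The same term therefore dominates, and $P$ keeps its sign. Forms with no nonzero term still vanish. By Proposition~\ref{prop:witness}, $(\omega',F^+)$ is a witness.

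It remains to normalize the word. Suppose that a witness works with $\lambda$ and has the letter $\cst$ at positions $r$ and $r+1$. Substituting $t_{r+1}^\lambda$ for the variable $t_r$ removes one of these letters, and the new witness works with $\lambda^2$. Conversely, any letter can be inserted, by letting the map ignore the new coordinate. These two operations turn $\omega'$ into a word of $\cW_d$.
\end{proof}

\begin{thm}\label{thm:normal}
A predicate of dimension $d$ is unbounded if and only if it has a witness $(\omega,F)$ with $\omega\in\cW_d$ and $F:\IR^{2d+1}\to\IR^d$. No proper subset of $\cW_d$ has this property.
\end{thm}

\begin{proof}
The equivalence follows from Corollary~\ref{cor:equiv} and Proposition~\ref{prop:short}. By Example~\ref{ex:all}, the predicate $\psi_\varepsilon$ requires the word of $\cW_d$ whose arrows spell $\varepsilon$.
\end{proof}

\begin{rem}
Fix finitely many predicates of dimension $d$, and call a sequence homogeneous if each of them has a constant truth value on its increasing tuples. There are finitely many vectors of truth values. So the vector of every long enough homogeneous sequence occurs in all lengths. By Theorem~\ref{thm:normal}, it is also the vector of a definable image of the $(\omega,\lambda)$-sequences, for some $\omega\in\cW_d$ and some $\lambda$. This is our answer to Question~3 of~\cite{BM14}. The map may depend on the chosen predicates, but the set of words does not. Minimality is meant within $\cW_d$: one long word containing all the words of $\cW_d$ as subwords would also do.
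\end{rem}

\subsection{Decidability and Synthesis}

\begin{thm}\label{thm:dec}
Problems~\ref{prob:es} and~\ref{prob:unb} are decidable in time $2^{2^{s^{O(1)}}}$, where $s$ is the size of the input, including the dimension and the arities in unary. Moreover, given a predicate, one can compute a witness with word in $\cW_d$ if it is unbounded, and the maximal length of its chains otherwise.
\end{thm}

\begin{proof}
By Proposition~\ref{prop:es}, it suffices to treat Problem~\ref{prob:unb}. We test condition~(2) of Corollary~\ref{cor:equiv}. Below, \emph{exponential} means $2^{s^{O(1)}}$. A doubly exponential quantity raised to an exponential power is still doubly exponential. We also recall that the faces of an arrangement of $h$ rational hyperplanes in dimension $q$ can be listed, with a rational point in each, in time polynomial in $(h+1)^q$ and the bit size. For this, one adds the hyperplanes one at a time and uses linear programming.

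The number $M$ is polynomial in $s$. With auxiliary variables for the vectors $Ug_h$, the formulas~\eqref{eq:exists} and~\eqref{eq:forall} have polynomial size. By Theorem~\ref{thm:qe}, each $\chi_m$ is computed in exponential time. It has exponentially many terms, hence doubly exponentially many patterns $\sigma$.

For each $\sigma$, the set $C$ has an existential definition of exponential size, in exponentially many variables. So $\widehat C$ is computed in doubly exponential time. A pure system $(\cS^{m,\sigma})_\pi$ can be feasible only if, at some point, each marked monomial of $\pi$ is strictly the largest monomial of its polynomial. These patterns $\pi$ are read off the arrangement of the hyperplanes $\langle\nu-\nu',\cdot\rangle=0$, where $\nu\ne\nu'$ are exponent vectors of $\widehat C$. This arrangement has doubly exponentially many hyperplanes, in exponential dimension.

Each pure system has doubly exponentially many forms, and this bounds the number of steps of the word procedure. At each step, usefulness depends only on the letter and on the signs of the numbers $L(\alpha,\beta,\dots,\beta)$ and $L_h(\beta)$. A useful move is thus found, or shown not to exist, by inspecting an arrangement with the same bounds. The total time is doubly exponential.

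If $\psi$ is unbounded, we enumerate the triples consisting of $\omega\in\cW_d$, an integer $\lambda$ and a parameter-free formula for $F$, and we test each of them with Theorem~\ref{thm:qe}. This search terminates by Corollary~\ref{cor:equiv} and Proposition~\ref{prop:short}. If $\psi$ is not unbounded, we test for chains of length $1,2,\dots$ until there is none. We claim no time bound for these two searches.
\end{proof}

\begin{thm}\label{thm:param}
Let $\psi(z;x_1,\dots,x_k)$ be a quantifier-free formula with integer coefficients. The set of real tuples $z$ for which $\psi(z;\cdot)$ is unbounded is semialgebraic, and a quantifier-free formula for it can be computed. The same holds for the set of parameters for which a finite set of such predicates is Erd\H{o}s--Szekeres.
\end{thm}

\begin{proof}
We keep $z$ as a free variable in both quantifier eliminations. The formulas $\chi_m$ and their patterns $\sigma$ are then the same for all $z$, and so are the sets $\cM$. The coefficients of each formula $\widehat C$ are polynomials in $z$. A pattern $\pi$ of $\widehat C$ prescribes their signs, and the monomials of $(\cS^{m,\sigma})_\pi$ depend only on $m$, $\sigma$ and $\pi$.

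Corollary~\ref{cor:equiv} holds for predicates with real coefficients. Hence $\psi(z;\cdot)$ is unbounded if and only if $z$ satisfies the sign conditions of an accepting pattern $\pi$ on whose system the word procedure succeeds. This is a computable finite disjunction. The last claim follows from Proposition~\ref{prop:es}.
\end{proof}

\begin{rem}
Theorem~\ref{thm:dec} also decides whether a semialgebraic graph has finite clique number, and whether the runs of a transitive semialgebraic transition relation have bounded length. Applied to the predicate $\theta(x_1,y_2)\wedge\neg\theta(x_2,y_1)$ on pairs $(x_h,y_h)$, it decides whether a formula $\theta(x,y)$ of the real field is stable.
\end{rem}

\section{Conclusion}

We have shown that semialgebraic Erd\H{o}s--Szekeres statements are decidable in every dimension, which answers a question of Bukh and Matou\v{s}ek. The proof encodes long sequences by words which keep only the order of their scales. Words from a fixed finite set suffice in each dimension, and every false statement has a computable family of counterexamples described by one word and one semialgebraic map. We do not know the exact complexity of the problem. Our arguments rely on polynomials, and we leave open whether they extend to other o-minimal structures with a decidable theory.

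\begin{thebibliography}{BMRT04}\small

\bibitem[ADFG10]{ADFG10} C.~Alias, A.~Darte, P.~Feautrier, and L.~Gonnord. Multi-dimensional rankings, program termination, and complexity bounds of flowchart programs. In \emph{Proc.\ SAS}, 2010.

\bibitem[Ale13]{Ale13} D.~Alessandrini. Logarithmic limit sets of real semi-algebraic sets. \emph{Advances in Geometry}, 13, 2013.

\bibitem[AT26]{AT26} A.~Adibelli and I.~Tomon. Ramsey theory of low-degree semialgebraic relations. arXiv:2602.18316, 2026.

\bibitem[BBC10]{BBC10} P.~Bouyer, T.~Brihaye, and F.~Chevalier. O-minimal hybrid reachability games. \emph{Logical Methods in Computer Science}, 6(1:1), 2010.

\bibitem[BGLZ24]{BGLZ24} P.~Bergstr\"a\ss er, M.~Ganardi, A.~W. Lin, and G.~Zetzsche. Ramsey quantifiers in linear arithmetics. \emph{Proc.\ ACM Program.\ Lang.}, 8(POPL), 2024.

\bibitem[BLN17]{BLN17} B.~Bukh, P.-S. Loh, and G.~Nivasch. Classifying unavoidable Tverberg partitions. \emph{Journal of Computational Geometry}, 8, 2017.

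\bibitem[BM14]{BM14} B.~Bukh and J.~Matou\v{s}ek. Erd\H{o}s--Szekeres-type statements: Ramsey function and decidability in dimension~1. \emph{Duke Mathematical Journal}, 163(12):2243--2270, 2014. arXiv:1207.0705.

\bibitem[BMN11]{BMN11} B.~Bukh, J.~Matou\v{s}ek, and G.~Nivasch. Lower bounds for weak epsilon-nets and stair-convexity. \emph{Israel Journal of Mathematics}, 182, 2011.

\bibitem[BMRT04]{BMRT04} T.~Brihaye, C.~Michaux, C.~Rivi\`ere, and C.~Troestler. On o-minimal hybrid systems. In \emph{Proc.\ HSCC}, 2004.

\bibitem[BPR96]{BPR96} S.~Basu, R.~Pollack, and M.-F. Roy. On the combinatorial and algebraic complexity of quantifier elimination. \emph{Journal of the ACM}, 43(6):1002--1045, 1996.

\bibitem[CFP$^+$14]{CFPSS14} D.~Conlon, J.~Fox, J.~Pach, B.~Sudakov, and A.~Suk. Ramsey-type results for semi-algebraic relations. \emph{Transactions of the AMS}, 366:5043--5065, 2014.

\bibitem[Cow79]{Cow79} J.~Cowles. The theory of Archimedean real closed fields in logics with Ramsey quantifiers. \emph{Fundamenta Mathematicae}, 103, 1979.

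\bibitem[EMRS14]{EMRS14} M.~Eli\'a\v{s}, J.~Matou\v{s}ek, E.~Rold\'an-Pensado, and Z.~Safernov\'a. Lower bounds on geometric Ramsey functions. \emph{SIAM Journal on Discrete Mathematics}, 28, 2014. arXiv:1307.5157.

\bibitem[ES35]{ES35} P.~Erd\H{o}s and G.~Szekeres. A combinatorial problem in geometry. \emph{Compositio Mathematica}, 2:463--470, 1935.

\bibitem[JT23]{JT23} Z.~Jin and I.~Tomon. Ramsey numbers of semi-algebraic and semi-linear hypergraphs. \emph{Journal of Combinatorial Theory, Series B}, 163, 2023. arXiv:2208.01010.

\bibitem[P\'or18]{Por18} A.~P\'or. Universality of vector sequences and universality of Tverberg partitions. arXiv:1805.07197, 2018.

\bibitem[Ros81]{Ros81} D.~A. Rosenthal. \emph{The classification of the order indiscernibles of real closed fields and other theories}. PhD thesis, University of Wisconsin--Madison, 1981.

\bibitem[Tar51]{Tar51} A.~Tarski. \emph{A Decision Method for Elementary Algebra and Geometry}. University of California Press, 1951.

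\bibitem[TZ12]{TZ12} K.~Tent and M.~Ziegler. \emph{A Course in Model Theory}. Cambridge University Press, 2012.

\bibitem[vdD98]{vdD98} L.~van den Dries. \emph{Tame Topology and O-minimal Structures}. Cambridge University Press, 1998.

\end{thebibliography}

\end{document}
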